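\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\tTh}{\widetilde{\Theta}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}

\title{The Subspace Sketch Problem for All Positive Exponents and All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{$\ell_p$ subspace sketch} of an $n\times d$ matrix $A$ is a bit string from which $\|Ax\|_p^p$ can be estimated within a factor $1\pm\eps$. Li, Wang and Woodruff proved that $\tOm(d/\eps^2)$ bits are needed when $p$ is not an even integer and $d=\Omega(\log(1/\eps))$. We determine the size of the sketch, up to logarithmic factors, for every $p>0$, every $d\ge2$ and every small $\eps$. If $p$ is not even, the answer is
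\[
\tTh\big(d^{\max\{1,p/2\}}\,\eps^{-2(d-1)/(d+2p)}\big)
\]
bits when each query must succeed with constant probability, and $d$ times as much when all queries must succeed together. If $p$ is even, the two answers are $\tTh(\min\{d^{p/2}/\eps^2,\,d^{(p+1)/2}/\eps,\,d^p\})$ and $\tTh(\min\{d^{p/2+1}/\eps,\,d^p\})$.

For non-even $p$, the displayed quantity is also the dimension $N$ needed to $(1+\eps)$-embed every $d$-dimensional subspace of $L_p$ into $\ell_p^N$. In particular the classical bound $d^{p/2}/\eps^2$ for $p>2$ is nearly optimal, which answers a question of Li. For $1\le p<2$ and $\eps\ge d^{-O(1)}$ we prove $N=\Omega(d/\eps^2)$ with no logarithmic loss, matching recent upper bounds up to a constant.
\end{abstract}

\section{Introduction}

A sketch replaces a large input by a short summary that can still answer a prescribed family of queries. In numerical linear algebra the input is typically a tall matrix $A$, and the basic query asks for the length of $Ax$. Summaries of this kind underlie many algorithms for regression and for data streams; see the survey~\cite{W14}. Li, Wang and Woodruff~\cite{LWW} asked how small such a summary can be when its form is unrestricted. Write $F_A(x)=\|Ax\|_p^p$.

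\begin{definition}\label{def:sketch}
Fix $p>0$. Given $\eps>0$ and an $n\times d$ matrix $A$ with integer entries of $O(\log(nd))$ bits, an \emph{$\ell_p$ subspace sketch} is a random bit string that determines a function $Q:\R^d\to\R$. In the \emph{for-each} version, for every $x$ we require $Q(x)=(1\pm\eps)F_A(x)$ with probability at least $0.9$. In the \emph{for-all} version, with probability at least $0.9$ this must hold for all $x$ at once.
\end{definition}

One way to build a sketch is to replace $A$ by a matrix with fewer rows. Let $N_p(d,\eps)$ be the least $N$ such that for every real matrix $A$ with $d$ columns there is $B\in\R^{N\times d}$ with $F_B(x)=(1\pm\eps)F_A(x)$ for all $x$.

The main theorem of~\cite{LWW} is a for-each lower bound of $\tOm(d/\eps^2)$ bits,\footnote{The notations $\tO$, $\tOm$, $\tTh$ hide powers of $\log(d/\eps)$. Upper bounds on the number of bits may also hide powers of $\log n$. All constants may depend on $p$.} valid when $p$ is not a positive even integer and $d=\Omega(\log(1/\eps))$. It is nearly tight for $p<2$. For $p>2$ the same paper gives a second lower bound, $\tOm(d^{p/2})$, but its upper bound matches neither of the two when both $d$ and $1/\eps$ grow. For constant $d$ the exponent of $1/\eps$ is smaller than $2$~\cite{LLW}. For even $p$ the function $F_A$ is a polynomial, which can be stored exactly in $\tO(d^p)$ bits. This leaves the following question.
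\begin{center}
\emph{What is the size of the best sketch as a joint function of $d$ and $\eps$, for each $p$?}
\end{center}

\subsection{Our Contributions}

We answer this question up to logarithmic factors. Throughout,
\[
q=\max\{1,p/2\},\qquad d\ge2,\qquad 0<\eps\le\eps_0(p),
\]
and lower bounds for sketches assume $n\ge d^q/\eps^2$.

\begin{theorem}\label{thm:main}
Let $p\in(0,\infty)\setminus2\Z$, and put $\Lambda=d^{q}\,\eps^{-2(d-1)/(d+2p)}$.
\begin{enumerate}
\item[(i)] The for-each version has complexity $\tTh(\Lambda)$ bits.
\item[(ii)] The for-all version has complexity $\tTh(d\Lambda)$ bits.
\item[(iii)] $N_p(d,\eps)=\tTh(\Lambda)$.
\end{enumerate}
\end{theorem}

No relation between $d$ and $\eps$ is assumed, and the hidden constants do not depend on $d$. When $d=\Omega(\log(1/\eps))$ we have $\Lambda=\Theta(d^q/\eps^2)$. Thus for $p>2$ the lower bound $\tOm(d/\eps^2+d^{p/2})$ of~\cite{LWW} improves to $\tOm(d^{p/2}/\eps^2)$. At $\eps=d^{-(p-2)/4}$, for example, it rises from $d^{p/2}$ to $d^{p-1}$. The matching for-each upper bound is also new.

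Even exponents behave differently well before $\eps$ is small enough to justify storing the whole polynomial.

\begin{theorem}\label{thm:even}
Let $p$ be a positive even integer. The for-each and for-all versions have complexity
\[
\tTh\Big(\min\Big\{\frac{d^{p/2}}{\eps^2},\ \frac{d^{(p+1)/2}}{\eps},\ d^p\Big\}\Big)
\qquad\text{and}\qquad
\tTh\Big(\min\Big\{\frac{d^{p/2+1}}{\eps},\ d^p\Big\}\Big)
\]
bits, respectively. Both lower bounds hold without logarithmic loss.
\end{theorem}

For $p<2$ we remove the logarithms from the lower bounds whenever $1/\eps$ is at most polynomial in $d$.

\begin{theorem}\label{thm:sharp}
Let $0<p<2$ and $d\ge C\log(1/\eps)$ for a sufficiently large $C=C(p)$. Put
\[
\lambda=\frac{\log(d/\eps)}{\log(d/\log(1/\eps))}.
\]
The for-each version requires $\Omega(d/(\eps^2\lambda^{p+1}))$ bits, the for-all version requires $\Omega(d^2/(\eps^2\lambda^{p+1}))$ bits, and
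\[
N_p(d,\eps)=\Omega\Big(\frac{d}{\eps^2\lambda^{p+1}\log(2\lambda)}\Big).
\]
\end{theorem}

Here $\lambda=O(\log(1/\eps))$ always, and $\lambda=O(1)$ when $\eps\ge d^{-O(1)}$. Some loss is unavoidable in general. When $d=\Theta(\log(1/\eps))$, Proposition~\ref{prop:logs} gives $N_p(d,\eps)=o(d^q/\eps^2)$ for all $p>3/2$. It also shows that the $\tOm(d/\eps^2)$ of~\cite{LWW} cannot be replaced by $\Omega(d/\eps^2)$ when $p>3$.

\paragraph{Streaming Coresets.} Wang, Woodruff, Xie and Zhou~\cite{WWXZ} maintain an $\ell_p$ subspace embedding of a stream of rows in $\tO(d^{p/2+1}/\eps^2)$ words for $p>2$. The memory of such an algorithm is a for-all sketch. By Theorem~\ref{thm:main}, their bound is therefore nearly optimal in $d$ and $\eps$ jointly when $p$ is not even and $d=\Omega(\log(1/\eps))$.

\paragraph{What Remains Open.} Outside the range of Corollary~\ref{cor:sharp} below, we do not determine the powers of the logarithms. We do not determine $N_p(d,\eps)$ for even $p\ge4$, and we do not treat $p=0$.

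\subsection{Connection with Banach Space Theory}

For $p\ge1$, and up to a constant factor in $\eps$, the number $N_p(d,\eps)$ is the least $N$ such that every $d$-dimensional subspace of $L_p$ embeds into $\ell_p^N$ with distortion $1+\eps$. The bound $N_p(d,\eps)=\tO(d^q/\eps^2)$ is classical~\cite{BLM,Tal90,Tal95,LT,SZ}. Li~\cite{Li1} recently proved $N_p(d,\eps)=\tOm(d/\eps^2)$ for non-even $p\ge1$ and $d=\Omega(\log(1/\eps))$, and stated the bound $\tOm(d^{p/2}/\eps^2)$ for $p>2$ as an open problem. Theorem~\ref{thm:main}(iii) proves it.

The logarithms in the upper bound have recently been removed for $1\le p<2$. Reis and Rothvoss~\cite{RR} showed $N_1(d,\eps)=O(d/\eps^2)$, and Dai and Kosov~\cite{DK} showed the same bound for $1<p<2$. Combining their results with Theorem~\ref{thm:sharp} gives the exact order.

\begin{corollary}\label{cor:sharp}
Fix $1\le p<2$ and $K>0$. If $d^{-K}\le\eps\le\eps_0(p,K)$, then $N_p(d,\eps)=\Theta_{p,K}(d/\eps^2)$.
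\end{corollary}

\subsection{Comparison with Prior Work}

\paragraph{Large Dimensions.} The closest result is that of Li~\cite{Li1}, who proved a for-all lower bound of $\Omega(d^2/(\eps^2\log^{p+6}(1/\eps)))$ bits for non-even $p\ge1$. He attaches additional data to each vector of the instance of~\cite{LWW} and recovers it from derivatives of $F_A$. Our instances use this idea too, in a different form. For $p>2$ we gain a factor of about $d^{p/2-1}$, and for $p<2$ we replace $\log^{p+6}(1/\eps)$ by $\lambda^{p+1}$.

The for-each upper bound of~\cite{LWW} for $p>2$ composes row sampling with the moment sketch of~\cite{GW}. If one keeps track of $\eps$, it gives $\tO(d^{p/2}\eps^{-4+4/p})$ bits. Among even exponents, the case $p=2$ was understood~\cite{ACK,LWW}.

\paragraph{Constant Dimensions.} For fixed $d$, the exponent $2(d-1)/(d+2p)$ is known. The lower bound is due to Bourgain, Lindenstrauss and Milman~\cite{BLM} for $p=1$, and to Li, Lin and Woodruff~\cite{LLW} in general. Upper bounds were proved in~\cite{Mat,Sie} for $p=1$, in~\cite{LLW} for integer $p$, and in~\cite{Li2} for all $p\ge1$. The bound in~\cite{Li2} has no logarithmic factor, so for fixed $d$ it is sharper than ours. These results are stated with constants depending on $d$. We obtain a polynomial dependence on $d$, which is what joins the small-dimensional and large-dimensional regimes.

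\subsection{Our Techniques}

\paragraph{A Kernel Bound in Every Dimension.} As in~\cite{LWW}, the starting point is that the functions $y\mapsto|\ip{u_i}{y}|^p$ are far from linearly dependent. We take $y$ Gaussian and expand in Hermite polynomials, a device familiar from the analysis of neural network kernels~\cite{OS}. If the $u_i$ are separated, every component of high degree has a Gram matrix close to the identity. The function $|s|^p$ has enough mass in high degrees exactly when $p$ is not even.

\paragraph{An $\tOm(d^{p/2}/\eps^2)$ Lower Bound.} A hard instance with about $\eps^{-2}$ rows fits in dimension $k=O(\log(1/\eps))$. Placing copies in orthogonal subspaces, as in~\cite{LWW}, gives $d/k$ copies. We instead tensor the instance with nearly orthogonal vectors $v_1,\dots,v_m\in\R^{\Theta(d/k)}$. A query aimed at one copy receives a contribution of order $(k/d)^{p/2}$ from each other copy, so there is room for $m\approx(d/k)^{p/2}$ copies. We also append about $d/2$ random signs to every row. These appear in the term of $F_A$ that is linear in the new query coordinates, and the nonlinear terms concentrate around a known mean. This gives the for-all bound, from which the other two bounds follow.

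\paragraph{Removing Logarithms.} For $p<2$ we use one copy with $k\approx d/2$, so that a bounded Hermite degree suffices when $\eps\ge d^{-O(1)}$. Passing from bits to rows normally costs a logarithm, because the rows must be rounded. We send the rows through a Gaussian channel instead. On average, noise in the rows acts like smoothing of the query, and our instance remains hard after smoothing.

\paragraph{Upper Bounds.} For $p>2$ we combine the layered subsampling of Indyk and Woodruff~\cite{IW} with a telescoping estimator in the style of Braverman and Ostrovsky~\cite{BO}. Its variance is governed by $\|y\|_2^2\|y\|_{2p-2}^{2p-2}$, a quantity that also occurs in Ganguly's estimator~\cite{Gan}. After sampling by Lewis weights, $y$ has no large coordinates, and this quantity is small. For even $p$ we sample the moment tensor and then compress the residual. For small $d$ we follow the halving approach of~\cite{Mat,Sie,Li2}. The new ingredient there is an approximation of the query vectors by a low-dimensional subspace, with a loss that is only polynomial in $d$.

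\section{Preliminaries}

The letters $C,c$ denote positive constants that depend only on $p$ and may change from line to line. We write $\phi(s)=|s|^p$, and $\gamma$ is a standard normal variable. The function $Q$ of Definition~\ref{def:sketch} is assumed to be Borel measurable. In upper bounds we may assume that $A$ has rank $d$, by restricting to its row space.

\begin{lemma}[{\cite{Lew}; \cite{SZ} for $p<1$}]\label{lem:lewis}
If $A$ has rank $d$, then after an invertible linear change of variables its nonzero rows are $a_i=\mu_i^{1/p}u_i$, where $\mu$ is a probability vector, $\|u_i\|_2=1$, and $\sum_i\mu_iu_iu_i^T=I/d$.
\end{lemma}

In these \emph{Lewis coordinates},
\begin{equation}\label{eq:lewis}
d^{-q}\|x\|_2^p\le F_A(x)\le\|x\|_2^p,\qquad\text{and hence}\qquad|\ip{a_i}{x}|^p\le d^q\mu_iF_A(x).
\end{equation}
The lower bound follows from Jensen's inequality if $p\ge2$, and from $|s|^p\ge s^2$ on $[-1,1]$ if $p\le2$.

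A \emph{coreset} of size $N$ is a choice of weights $w_i\ge0$, at most $N$ of them nonzero, such that $\sum_iw_i|\ip{a_i}{x}|^p=(1\pm\eps)F_A(x)$ for all $x$. For an integer matrix it yields a for-all sketch with $O(Nd\log(nd/\eps))$ bits and error $2\eps$. Indeed, the query $x=a_i$ shows that $w_i\le\poly(nd)$ for every nonzero row, and rounding all weights down to multiples of $\eps$ costs at most $\eps F_A(x)$.

\begin{theorem}[Known upper bounds]\label{thm:known}
For every $p>0$ there are coresets of size $\tO(d^q/\eps^2)$~\cite{Tal90,Tal95,LT,SZ,WY}. For $0<p\le2$ there are for-each sketches with $\tO(d/\eps^2)$ bits~\cite{Ind,LWW}.
\end{theorem}

\begin{lemma}[Partial coloring~\cite{LM}]\label{lem:LM}
Let $v_1,v_2,\ldots\in\R^N$ be finitely many vectors, and let $t_j\ge0$ satisfy $\sum_je^{-t_j^2/16}\le N/16$. There is $s\in[-1,1]^N$, with at least $N/2$ coordinates in $\{-1,1\}$, such that $|\ip{s}{v_j}|\le t_j\|v_j\|_2$ for all $j$.
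\end{lemma}

(In~\cite{LM} the coordinates are within an arbitrarily small distance of $\pm1$. The form above follows by compactness.)

We shall also use a version of Bernstein's inequality. Its hypothesis on $g$ holds for $g=\gamma$, and for $g=\ip{\sigma}{z}$ with $\sigma$ a uniform sign vector and $\|z\|_2=1$.

\begin{lemma}\label{lem:dev}
Let $r\ge1$ and $|Z|\le5^r$. For each $z\in Z$, let $(X_{i,z})_i$ be independent random variables with $|X_{i,z}|\le Kg_{i,z}^2$, where $\E e^{g_{i,z}^2/4}\le\sqrt2$. Suppose that $\sum_i\|X_{i,z}\|_{L_4}^2\le V$ for every $z$. Then
\[
\Big\|\max_{z\in Z}\Big|\sum_i(X_{i,z}-\E X_{i,z})\Big|\Big\|_{L_2}\le C(\sqrt{Vr}+Kr).
\]
\end{lemma}
\begin{proof}
Let $X=X_{i,z}$ and $|a|\le1/(8K)$. By Cauchy--Schwarz, $\E X^2e^{|aX|}\le2\|X\|_{L_4}^2$. Since $e^s\le1+s+s^2e^{|s|}/2$, we get $\E e^{a(X-\E X)}\le\exp(a^2\|X\|_{L_4}^2)$. By Chernoff's method, for fixed $z$ the sum exceeds $2\sqrt{Vt}+8Kt$ in absolute value with probability at most $2e^{-t}$. Take a union bound over $Z$ and integrate.
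\end{proof}

\section{A Lower Bound in Every Dimension}

This section develops the tools used in our lower bounds, and applies them to the simplest instance.

\subsection{Spectrum of the Kernel}

Call unit vectors $u_1,\dots,u_M\in\R^k$ \emph{$\ell$-separated} if $|\ip{u_i}{u_{i'}}|^\ell\le1/(2M)$ whenever $i\ne i'$.

\begin{lemma}\label{lem:sep}
Let $k,M\ge2$. There are $M$ $\ell$-separated unit vectors in $\R^k$ in either of the following cases:
\[
\text{(a)}\ \ \ell\ge2M^{2/(k-1)}\ln(2M);\qquad\qquad
\text{(b)}\ \ k-1>2\ln M\ \text{ and }\ \ell\ge\frac{2\ln(2M)}{\ln\frac{k-1}{2\ln M}}.
\]
\end{lemma}
\begin{proof}
For a fixed unit vector $u$ and a uniform unit vector $v$, the variable $1-\ip{u}{v}^2$ has density proportional to $s^{(k-3)/2}(1-s)^{-1/2}$ on $[0,1]$. The second factor is increasing, so $\Pr\{1-\ip{u}{v}^2\le s\}\le s^{(k-1)/2}$. Hence we can greedily choose $M$ vectors with $\ip{u_i}{u_{i'}}^2\le1-M^{-2/(k-1)}$. The right-hand side is at most $\exp(-M^{-2/(k-1)})$, which gives (a). It is also at most $2\ln M/(k-1)$, which gives (b).
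\end{proof}

Let $H_t$ be the orthonormal Hermite polynomials, and write $\hat\psi(t)=\E\psi(\gamma)H_t(\gamma)$. From now on $y\sim N(0,I_k)$ in all lower bounds. Recall that for unit vectors $u,v$, the expectation $\E H_t(\ip{u}{y})H_{t'}(\ip{v}{y})$ equals $\ip{u}{v}^t$ if $t=t'$, and vanishes otherwise. Recall also that $\widehat{\psi'}(t-1)=\sqrt t\,\hat\psi(t)$.

\begin{lemma}\label{lem:gram}
Let $u_1,\dots,u_M$ be $\ell$-separated. Suppose that $\E\psi(\gamma)^2<\infty$ and $\sum_{t\ge\ell}\hat\psi(t)^2\ge\kappa^2>0$. Then for all $a\in\R^M$,
\[
\E\Big(\sum_ia_i\psi(\ip{u_i}{y})\Big)^2\ge\frac{\kappa^2}2\|a\|_2^2.
\]
\end{lemma}
\begin{proof}
The left-hand side is $\sum_t\hat\psi(t)^2a^TG_ta$, where $G_t=(\ip{u_i}{u_{i'}}^t)_{i,i'}$. Every $G_t$ is positive semidefinite. For $t\ge\ell$, Gershgorin's theorem gives $G_t\succeq I/2$.
\end{proof}

\begin{lemma}\label{lem:hermite}
If $p\notin2\Z$, then $\hat\phi(t)^2\ge ct^{-p-3/2}$ for every even $t\ge2$.
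\end{lemma}
\begin{proof}
Let $h_t=\sqrt{t!}\,H_t$. Using $s\phi'(s)=p\phi(s)$, Gaussian integration by parts, and the identities $sh_t-h_t'=h_{t+1}$ and $sh_{t+1}=h_{t+2}+(t+1)h_t$, we obtain
\[
p\,\E[\phi h_t]=\E\big[\phi\cdot(\gamma h_{t+1}-h_t)\big]=\E[\phi h_{t+2}]+t\,\E[\phi h_t].
\]
Thus $\hat\phi(t+2)=(p-t)\hat\phi(t)/\sqrt{(t+1)(t+2)}$. Since $\hat\phi(0)>0$ and $p$ is not even, no even coefficient vanishes. Moreover $\hat\phi(t+2)^2/\hat\phi(t)^2=1-(2p+3)/t+O(t^{-2})$. Multiplying these ratios over even $t$ proves the claim.
\end{proof}

\subsection{Recovering Signs}

Our instances encode independent uniform sign matrices $\sigma=(\sigma_1,\dots,\sigma_m)$, where $\sigma_j\in\{-1,1\}^{M\times r}$. Fix a $\frac12$-net $Z$ of the unit sphere of $\R^r$ with $|Z|\le5^r$, so that $\max_{z\in Z}|\ip{v}{z}|\ge\|v\|_2/2$ for all $v$. For a possibly random function $G(y,z)$, put
\[
\|G\|_*=\Big(\E\max_{z\in Z}G(y,z)^2\Big)^{1/2}.
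\]
The expectation is over all sources of randomness, and $y$ is independent of the others. Given $u_1,\dots,u_M$ and $\psi$ as in Lemma~\ref{lem:gram}, and a matrix $X\in\R^{M\times r}$ with rows $X_i$, define
\[
V_X(y,z)=\frac1M\sum_{i=1}^M\psi(\ip{u_i}{y})\ip{X_i}{z}.
\]

\begin{lemma}\label{lem:decode}
For $j\in[m]$, let $X^{(j)}$ be a matrix determined by $\sigma$ with $\E\|X^{(j)}-\sigma_j\|_F^2\le Mr/100$. Suppose that a random variable $\Pi$ determines functions $G_j$ with
\[
\|G_j-V_{X^{(j)}}\|_*\le\frac\kappa{60}\sqrt{r/M}\qquad\text{for all }j.
\]
Then the mutual information satisfies $I(\sigma;\Pi)\ge mMr/2$.
\end{lemma}
\begin{proof}
Let $\|\cdot\|_\circ$ be defined like $\|\cdot\|_*$, with the expectation over $y$ only. Applying Lemma~\ref{lem:gram} to each column of $X$ gives $\|V_X\|_\circ^2\ge\kappa^2\|X\|_F^2/(8M^2)$. Given $\Pi$, let $Y^{(j)}$ minimize $\|G_j-V_Y\|_\circ$ over $Y$. By the triangle inequality,
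\[
\E\|Y^{(j)}-X^{(j)}\|_F^2\le\frac{32M^2}{\kappa^2}\|G_j-V_{X^{(j)}}\|_*^2\le\frac{Mr}{100}.
\]
Hence $\E\|Y^{(j)}-\sigma_j\|_F^2\le0.04Mr$. So the signs of the entries of the $Y^{(j)}$ differ from those of $\sigma$ in an expected fraction at most $0.04$ of the positions. The entries of $\sigma$ are independent, so Fano's inequality and concavity of the binary entropy $h$ give $I(\sigma;\Pi)\ge(1-h(0.04))mMr\ge mMr/2$.
\end{proof}

\subsection{Space Lower Bound}

An \emph{instance} consists of real matrices $A_\sigma$ and of queries $x_j(y,z)\in\R^d$, $j\in[m]$, that do not depend on $\sigma$. We require that $k,r\le d$, that $A_\sigma$ has at most $d^q/\eps^2$ rows and entries bounded by $C$, and that $\|x_j(y,z)\|_2\le\|y\|_2+\sqrt d$. Write $F_j(y,z)=F_{A_\sigma}(x_j(y,z))$. A message $\Pi$ is \emph{accurate} if it determines functions $Q_j$ with
\[
\|Q_j-F_j\|_*\le3\eps(1+\|F_j\|_*)\qquad\text{for all }j.
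\]
The next lemma treats our three problems together. Parts (ii) and (iii) are the repetition and rounding arguments of~\cite{LWW}.

\begin{lemma}\label{lem:message}
Every instance has an accurate message of length
\begin{enumerate}
\item[(i)] $S$, if the for-all version can be solved with $S$ bits;
\item[(ii)] $O((r+\log(d/\eps))S)$, if the for-each version can be solved with $S$ bits;
\item[(iii)] $O(N_p(d,\eps)\,d\log(d/\eps))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a matrix whose number of rows and whose entries are at most $\poly(d/\eps)$. For any constant $C'$, rounding its entries to a grid of suitable width $1/\poly(d/\eps)$ changes $F(x)$ by at most $(\eps/d)^{C'}\|x\|_2^p$. For large $C'$ this changes $F_j$ by at most $\eps/2$ in $\|\cdot\|_*$. After rounding and scaling, $A_\sigma$ is therefore a legal input.

For (i), send a string that is correct on all queries.

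For (ii), send $T$ independent sketches. Answer with their median, truncated to $[0,\Gamma\|x\|_2^p]$, where $\Gamma=\poly(d/\eps)$ is such that this interval contains the true value. For fixed $\sigma,j,y$, the answers for all $z\in Z$ are correct except with probability $5^re^{-cT}$. The exceptional event contributes at most $(5^re^{-cT})^{1/2}\poly(d/\eps)$ to the norm. This is at most $\eps$ for $T=C(r+\log(d/\eps))$.

For (iii), choose $B$ with $F_B=(1\pm\eps)F_{A_\sigma}$, with at most $N_p(d,\eps)$ rows and no more rows than $A_\sigma$. Each row $b$ satisfies $|\ip{b}{x}|^p\le2F_{A_\sigma}(x)$, so the entries of $B$ are at most $\poly(d/\eps)$. Send the rounded matrix $B$.
\end{proof}

\begin{theorem}\label{thm:smalllb}
Let $p\notin2\Z$. For every $d\ge2$ there is an instance with $r=1$ whose accurate messages have $\Omega(\eps^{-2(d-1)/(d+2p)}/\log^{p+1/2}(1/\eps))$ bits.
\end{theorem}
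\begin{proof}
Take $k=d$, $m=r=1$ and $\psi=\phi$. Choose $u_1,\dots,u_M$ by Lemma~\ref{lem:sep}(a), with $\ell=\lceil2M^{2/(d-1)}\ln(2M)\rceil$. By Lemma~\ref{lem:hermite} we may take $\kappa^2=c\ell^{-p-1/2}$. The rows of $A_\sigma$ are $((1+\sigma_i)/M)^{1/p}u_i$, and the query is $y$. For $z=\pm1$ we have
\[
F_1(y,z)=\frac1M\sum_i\phi(\ip{u_i}{y})+zV_\sigma(y,z),\qquad\|F_1\|_*\le C.
\]
The first term is known, so an accurate message determines $V_\sigma$ within $C\eps$. Lemma~\ref{lem:decode} applies if $C\eps\le\kappa/(60\sqrt M)$. For this it suffices that $\eps^2M^{(d+2p)/(d-1)}\ln^{p+1/2}(2M)\le c$. Choose
\[
M=\Big\lfloor\big(c\,\eps^{-2}\log^{-p-1/2}(1/\eps)\big)^{(d-1)/(d+2p)}\Big\rfloor.\qedhere
\]
\end{proof}

\section{Lower Bounds for $p\ge2$}

\subsection{Planting Many Copies}

Let $p\ge2$, $r=\lceil d/2\rceil$ and $1\le k\le\lfloor d/2\rfloor$. Put $D=\lfloor\lfloor d/2\rfloor/k\rfloor$, so that $d/(6k)\le D\le r$ and $Dk+r\le d$. Unused coordinates are set to zero.

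\begin{lemma}\label{lem:centers}
There is $c_0\in(0,1]$ such that, for $1\le m\le\max\{1,c_0D^{p-1}\}$, there are unit vectors $v_1,\dots,v_m\in\R^D$ whose inner products $\theta_{jl}=\ip{v_j}{v_l}$ satisfy, for every $j$,
\[
\sum_{l\ne j}|\theta_{jl}|^p\le CmD^{-p/2},\qquad\sum_{l\ne j}|\theta_{jl}|^{2p-2}\le\frac1{100}.
\]
\end{lemma}
\begin{proof}
The case $m=1$ is trivial. Otherwise take $2m$ independent uniform unit vectors. The two sums have expectations at most $CmD^{-p/2}$ and $CmD^{1-p}$. With probability at least $1/2$, both sums for a given $j$ are at most four times their expectations. In some outcome this holds for $m$ of the vectors, and we keep those.
\end{proof}

\begin{proposition}\label{prop:plant}
Let $m$ be as in Lemma~\ref{lem:centers}, and let $u_1,\dots,u_M\in\R^k$ be $\ell$-separated. Let $0<\kappa\le1$ satisfy $\kappa^2\le\sum_{t\ge\ell}\widehat{\phi'}(t)^2$. If
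\begin{equation}\label{eq:plant}
\eps\,(1+mD^{-p/2})\le c\,\kappa^2k^{1-p/2}M^{-1/2}
\end{equation}
for a sufficiently small $c$, then there is an instance whose accurate messages have at least $mMd/4$ bits.
\end{proposition}
\begin{proof}
Let $\tau=c_1\kappa k^{1-p/2}\le1$, where $c_1$ is a small constant, and let $\sigma_{l,i}$ be the $i$-th row of $\sigma_l$. The rows and queries are
\[
M^{-1/p}\big(v_l\otimes u_i,\ \sigma_{l,i}/\sqrt r\big)\quad(l\in[m],\ i\in[M]),
\qquad x_j(y,z)=(v_j\otimes y,\ \tau z).
\]
Condition~\eqref{eq:plant} implies $mM\le d^{p/2}/\eps^2$. Fix $j$, and put
\[
b_{li}=\theta_{jl}\ip{u_i}{y},\qquad g_{li}=\ip{\sigma_{l,i}}{z},\qquad s_{li}=\tau g_{li}/\sqrt r.
\]
Then $|s_{li}|\le\tau\le1$ and $F_j=\frac1M\sum_{l,i}\phi(b_{li}+s_{li})$. By Taylor's theorem,
\[
\phi(b_{li}+s_{li})=\phi(b_{li})+\phi'(b_{li})s_{li}+R_{li},\qquad|R_{li}|\le C(|b_{li}|^{p-2}s_{li}^2+|s_{li}|^p).
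\]

\emph{The linear term.} Take $\psi=\phi'$. Since $\phi'$ is odd and homogeneous of degree $p-1$,
\[
\frac1M\sum_{l,i}\phi'(b_{li})s_{li}=\frac\tau{\sqrt r}V_{X^{(j)}},\qquad
X^{(j)}=\sum_l\sign(\theta_{jl})|\theta_{jl}|^{p-1}\sigma_l.
\]
Lemma~\ref{lem:centers} gives $\E\|X^{(j)}-\sigma_j\|_F^2\le Mr/100$. We have
\[
F_j-\E_\sigma F_j=\frac\tau{\sqrt r}V_{X^{(j)}}+E_j,\qquad E_j=\frac1M\sum_{l,i}(R_{li}-\E_\sigma R_{li}).
\]

\emph{The remainder.} Fix $y$ and let $Y=1+\|y\|_2$. Then $|R_{li}|\le Kg_{li}^2$ with $K=CY^{p-2}\tau^2/r$. Using $|\theta|^{2p-4}r^{-1}\le|\theta|^{2p-2}+r^{1-p}$ and $m\le r^{p-1}$, we also get
\begin{align*}
\sum_{l,i}\|R_{li}\|_{L_4}^2
&\le CM\sum_l\big(Y^{2p-4}|\theta_{jl}|^{2p-4}\tau^4r^{-2}+\tau^{2p}r^{-p}\big)\\
&\le\frac{CMY^{2p-4}\tau^4}{r}\sum_l\big(|\theta_{jl}|^{2p-2}+r^{1-p}\big)\le\frac{CMY^{2p-4}\tau^4}{r}.
\end{align*}
By Lemma~\ref{lem:dev}, conditionally on $y$ the $L_2$ norm of $\max_z|E_j|$ is at most $CY^{p-2}\tau^2/\sqrt M$. Averaging over $y$ gives
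\[
\|E_j\|_*\le Ck^{p/2-1}\tau^2/\sqrt M=Cc_1\kappa\tau/\sqrt M.
\]

\emph{The size of $F_j$.} We have $F_j\le\frac CM\sum_{l,i}(|b_{li}|^p+|s_{li}|^p)$. The terms $|b_{li}|^p$ contribute at most $C\sum_l|\theta_{jl}|^p\le C(1+mD^{-p/2})$ to $\|F_j\|_*$. The sum $\frac1M\sum_{l,i}|s_{li}|^p$ has mean at most $Cmr^{-p/2}$ for every $z$. Its deviation from the mean has norm at most $C$, by the preceding calculation with $y=0$. Thus $\|F_j\|_*\le C(1+mD^{-p/2})$.

\emph{Decoding.} Given an accurate message, put $G_j=(\sqrt r/\tau)(Q_j-\E_\sigma F_j)$. By the last two estimates and~\eqref{eq:plant},
\[
\|G_j-V_{X^{(j)}}\|_*\le C(c/c_1+c_1)\,\kappa\sqrt{r/M}.
\]
Choose first $c_1$ and then $c$ small enough, and apply Lemma~\ref{lem:decode}.
\end{proof}

\begin{theorem}\label{thm:largep}
Let $p>2$, $p\notin2\Z$ and $d\ge C\log(1/\eps)$. Put $S_0=d^{p/2}\eps^{-2}\log^{3-7p/2}(1/\eps)$. The for-each version requires $\Omega(S_0)$ bits, the for-all version requires $\Omega(dS_0)$ bits, and $N_p(d,\eps)=\Omega(S_0/\log(d/\eps))$.
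\end{theorem}
\begin{proof}
Take
\[
k=\lceil12\ln(1/\eps)\rceil+1,\qquad M=\lfloor c\,\eps^{-2}\log^{3-3p}(1/\eps)\rfloor,\qquad m=\max\{1,\lfloor c_0D^{p/2}\rfloor\}.
\]
Lemma~\ref{lem:sep}(b) applies with $\ell=\lceil2\ln(2M)\rceil$. By Lemma~\ref{lem:hermite}, $\sum_{t\ge\ell}\widehat{\phi'}(t)^2\ge c\ell^{1/2-p}$, so we may take $\kappa^2=\Theta(\log^{1/2-p}(1/\eps))$. Then~\eqref{eq:plant} holds if the constant in $M$ is small enough, and $mM=\Omega(S_0)$. Apply Proposition~\ref{prop:plant} and Lemma~\ref{lem:message}, noting that $r+\log(d/\eps)=O(d)$.
\end{proof}

With one vector in each copy, no separation is needed and $p$ may be even.

\begin{corollary}\label{cor:evenall}
For every $p\ge2$, the for-all version requires $\Omega(\min\{d^{p/2+1}/\eps,\,d^p\})$ bits.
\end{corollary}
\begin{proof}
Use Proposition~\ref{prop:plant} with $k=M=1$, $\ell=0$, $\kappa=1$ and $m=\max\{1,\lfloor c\min\{D^{p/2}/\eps,D^{p-1}\}\rfloor\}$. Then apply Lemma~\ref{lem:message}(i).
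\end{proof}

\subsection{A Direct Bound for the For-Each Version}

\begin{theorem}\label{thm:eveneach}
For every $p\ge2$, the for-each version requires $\Omega(\min\{d^{p/2}/\eps^2,\,d^{(p+1)/2}/\eps,\,d^p\})$ bits.
\end{theorem}
\begin{proof}
For a small constant $c_1$, let
\[
r=\min\{d-1,\lfloor c_1/\eps^2\rfloor\},\qquad m=\max\Big\{1,\Big\lfloor c_1\min\Big\{\frac{d^{p/2}}{\eps\sqrt r},\frac{d^p}r\Big\}\Big\rfloor\Big\}.
\]
Let $O_1,\dots,O_m:\R^{r+1}\to\R^d$ be independent uniformly random linear isometries, known to the decoder. Encode uniform $\sigma_1,\dots,\sigma_m\in\{-1,1\}^r$ by the rows $a_j=O_j(1,\sigma_j/\sqrt r)$. As in Lemma~\ref{lem:message}, rounding the rows changes the values below by at most $\eps$.

To recover $\sigma_{j,t}$, query $x=O_j(1,e_t)$. Row $j$ contributes $(1+\sigma_{j,t}/\sqrt r)^p$. This differs from $1$ by at least $r^{-1/2}$, in the direction of $\sigma_{j,t}$.

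Given $O_j$ and $\sigma$, the other rows are independent and uniform on the sphere of radius $\sqrt2$. Their total contribution has a known mean $\bar F\le C(m-1)d^{-p/2}$, and variance at most $C(m-1)d^{-p}\le Cc_1/r$. For small $c_1$ it is within $r^{-1/2}/3$ of $\bar F$ with probability $0.99$. In that case a correct answer has error at most $C\eps(1+\bar F)\le C\sqrt{c_1/r}\le r^{-1/2}/3$.

Thus $\sign(Q(x)-\bar F-1)=\sigma_{j,t}$ with probability at least $0.89$. The $O_j$ are independent of $\sigma$, so by Fano's inequality the sketch has $\Omega(mr)$ bits. Finally, $mr=\Omega(\min\{d^{p/2}\sqrt r/\eps,\,d^p\})$ and $\sqrt r=\Theta(\min\{\sqrt d,1/\eps\})$.
\end{proof}

\section{Lower Bounds for $p<2$}

In this section we prove Theorem~\ref{thm:sharp}. Since $\phi''$ is unbounded, we first smooth $\phi$.

\begin{lemma}\label{lem:smooth}
For $0<p<2$ and $\eta>0$, the function $\varphi_\eta(s)=\E|s+\eta\gamma|^p$ satisfies $|\varphi_\eta''|\le C\eta^{p-2}$.
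\end{lemma}
\begin{proof}
By scaling, assume $\eta=1$. Then $\varphi_1''(s)=\E[\phi(s+\gamma)(\gamma^2-1)]$, which is bounded for $|s|\le1$. For $|s|>1$, we may subtract $\phi(s)+\phi'(s)\gamma$ from $\phi(s+\gamma)$ without changing the expectation. The difference is at most $C|s|^{p-2}\gamma^2\le C\gamma^2$ in absolute value. This follows from Taylor's theorem if $|\gamma|\le|s|/2$, and by bounding each term separately otherwise.
\end{proof}

\subsection{Lower Bounds for Sketches}

Let $k=\lfloor d/2\rfloor$, $r=\lceil d/2\rceil$ and $m=1$. If $2\le M\le d/\eps^2$, then $(k-1)/(2\ln M)\ge(d/\ln(1/\eps))^{1/2}$, because $d/\log(1/\eps)$ is large. By Lemma~\ref{lem:sep}(b), there is thus an integer $\ell\ge2$ with $\ell=O(\lambda)$ such that $\ell$-separated families of all these sizes exist in $\R^k$. Put
\[
\eta=\ell^{-1/2},\qquad\theta=\sqrt{1-\eta^2},\qquad\psi(s)=\varphi_\eta'(\theta s).
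\]
By Mehler's formula, $s\mapsto\varphi_\eta(\theta s)$ has Hermite coefficients $\theta^t\hat\phi(t)$. Hence $\hat\psi(t-1)=\sqrt t\,\theta^{t-1}\hat\phi(t)$. Summing over $\ell<t\le3\ell$ and using Lemma~\ref{lem:hermite}, we may take $\kappa^2=c\ell^{1/2-p}$.

Let $L=C\ell^{1-p/2}\ge1$ be an upper bound on $|\varphi_{\eta'}''|$ for all $\eta'\in[\eta/2,\eta]$. For small constants $c_1,c_2$, chosen in this order, set
\[
\rho=c_1\kappa/L\le1,\qquad M=\lfloor c_2\rho^2\kappa^2r/\eps^2\rfloor,\qquad\Delta=\rho\kappa\sqrt{r/M}\ge\eps/\sqrt{c_2}.
\]
Then $\rho^2\kappa^2=\Theta(\ell^{-p-1})$ and $M=\Omega(d/(\eps^2\lambda^{p+1}))$. Since $\ell=O(\log(1/\eps))$ and $\eps$ is small, $r\le M\le d/\eps^2$.

Let $u_1,\dots,u_M$ be $\ell$-separated, and let $\sigma_i$ now denote the $i$-th row of the single sign matrix $\sigma$. The instance has rows $M^{-1/p}(u_i,\sigma_i/\sqrt r)$ and queries $(y,\rho\sqrt r\,z)$. With $g_i=\ip{\sigma_i}{z}$, the query value and its smoothed version are
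\[
F(y,z)=\frac1M\sum_i\phi(\ip{u_i}{y}+\rho g_i),\qquad
\Phi(y,z)=\frac1M\sum_i\varphi_\eta(\theta\ip{u_i}{y}+\rho g_i).
\]
Each of $F(y,z)$, $F(\theta y,z)$ and $\Phi(y,z)$ is at most $2+\frac2M\sum_i(\ip{u_i}{y}^2+g_i^2)$. By Lemma~\ref{lem:dev} and $M\ge r$, all three have $\|\cdot\|_*$ norm at most $C$.

\begin{lemma}\label{lem:smoothdecode}
If $\Pi$ determines a function $G$ with $\|G-\Phi\|_*\le\Delta/120$, then $I(\sigma;\Pi)\ge Md/4$.
\end{lemma}
\begin{proof}
Expand each term of $\Phi$ to first order in $\rho g_i$. This gives
\[
\Phi-\E_\sigma\Phi=\rho V_\sigma+\frac1M\sum_i(R_i-\E_\sigma R_i),\qquad|R_i|\le L\rho^2g_i^2/2.
\]
By Lemma~\ref{lem:dev}, the last term has norm at most $CL\rho^2\sqrt{r/M}=Cc_1\Delta\le\Delta/120$. Apply Lemma~\ref{lem:decode} to $(G-\E_\sigma\Phi)/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for sketches]
Let $y'$ be an independent copy of $y$. Then $\theta y+\eta y'$ is standard Gaussian, and $\Phi(y,z)=\E_{y'}F(\theta y+\eta y',z)$. Given an accurate message with estimate $Q_1$, put $G(y,z)=\E_{y'}Q_1(\theta y+\eta y',z)$. By Jensen's inequality,
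\[
\|G-\Phi\|_*\le\|Q_1-F\|_*\le C\eps\le\Delta/120.
\]
So the message has at least $Md/4$ bits. Apply Lemma~\ref{lem:message}(i) and (ii).
\end{proof}

\subsection{Linear Embeddings}

Lemma~\ref{lem:message}(iii) would lose a factor $\log(d/\eps)$. We replace it by a message that carries little information, although it is not a finite string.

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $N_p(d,\eps)$]
Let $N=N_p(d,\eps)$. Clearly $N\ge d$, and we may assume $N\le M$. For each $\sigma$, choose $B$ with $N$ rows and $F_B=(1\pm\eps)F_{A_\sigma}$. Write
\[
F_B(x)=\sum_hw_h|\ip{b_h}{x}|^p,\qquad\|b_h\|_2=\sqrt2.
\]
The vectors $(u_i,\sigma_i/\sqrt r)$ also have norm $\sqrt2$, so averaging over a Gaussian $x$ shows that $\sum_hw_h\le1+\eps$. After splitting large weights and padding with zero weights, there are $2N$ terms, each with $w_h\le2/N$.

Put $\bar x=(\theta y,\rho\sqrt r\,z)$ and $s_h=\ip{b_h}{\bar x}$. Average the relation $F_B=(1\pm\eps)F_{A_\sigma}$ over the points $\bar x+\eta\xi/\sqrt2$, where $\xi\sim N(0,I_d)$. Using the equality of norms again, we get
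\begin{equation}\label{eq:smoothB}
\sum_hw_h\varphi_\eta(s_h)=(1\pm\eps)\Phi(y,z).
\end{equation}

\emph{The message.} Let $\nu=c_3(\rho\kappa/L)\sqrt{N/M}$ for a small constant $c_3$. Since $\rho\kappa/L=\Theta(\ell^{-3/2})$, we have $\nu\le\eta/6$. The message $\Pi$ consists of the weights $\tilde w_h$ obtained by rounding $w_h$ down to multiples of $\eps/(Nd)$, and the vectors $\tilde b_h=b_h+\nu\xi_h/\sqrt d$, where the $\xi_h\sim N(0,I_d)$ are independent. Each weight takes at most $2d/\eps+1$ values. By the capacity bound for the Gaussian channel, and since $\log(d/\eps)=O(d)$,
\begin{equation}\label{eq:capacity}
I(\sigma;\Pi)\le2N\log_2(2d/\eps+1)+Nd\log_2(1+2/\nu^2)\le CNd\log(2\ell M/N).
\end{equation}

\emph{The estimate.} If $\|y\|_2>2\sqrt d$, set $G=0$. This event has probability at most $e^{-d/2}$, and $\Phi\le C(d+\|y\|_2^2)$. So it contributes at most $Cde^{-d/8}\le\eps$ to $\|G-\Phi\|_*$.

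Otherwise $\|\bar x\|_2\le3\sqrt d$. Let $\nu'=\nu\|\bar x\|_2/\sqrt d\le3\nu$ and $\eta'=\sqrt{\eta^2-\nu'^2}\in[\eta/2,\eta]$, and set
\[
G(y,z)=\sum_h\tilde w_h\varphi_{\eta'}(\ip{\tilde b_h}{\bar x}).
\]
Here $\ip{\tilde b_h}{\bar x}=s_h+\nu'\gamma_h$, where for fixed $y,z$ the $\gamma_h$ are independent standard normals. Therefore $\E_\xi G=\sum_h\tilde w_h\varphi_\eta(s_h)$. As $\varphi_\eta(s_h)\le Cd$, this is within $C\eps$ of the left-hand side of~\eqref{eq:smoothB}.

For the fluctuation, Taylor's theorem gives
\[
G-\E_\xi G=\nu'\sum_h\tilde w_h\varphi_{\eta'}'(s_h)\gamma_h+\sum_h\tilde w_h(R_h-\E_\xi R_h),\qquad|R_h|\le CL\nu^2\gamma_h^2.
\]
A nonnegative function $f$ on $\R$ with $|f''|\le L$ satisfies $(f')^2\le2Lf$. Since $\varphi_{\eta'}(s)\le C(1+|s|^p)$, the first sum is a centered Gaussian of variance at most $CL\nu^2(1+F(\theta y,z))/N$. Taking the maximum over $Z$ costs a factor $C\sqrt r$, so its contribution to the norm is at most $C\nu\sqrt{Lr/N}$. By Lemma~\ref{lem:dev} and $N\ge r$, the second sum contributes at most $CL\nu^2\sqrt{r/N}$. Altogether,
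\[
\|G-\Phi\|_*\le C\eps+CL\nu\sqrt{r/N}\le C(\sqrt{c_2}+c_3)\Delta\le\Delta/120.
\]
Lemma~\ref{lem:smoothdecode} and~\eqref{eq:capacity} now give $M/N\le C\log(2\ell M/N)$. Hence $M/N\le C\log(2\ell)$.
\end{proof}

\section{An Upper Bound for the For-Each Version}

\begin{lemma}\label{lem:cs}
For $w\ge1$ and $0<\delta<1/2$, there is a random matrix $U$ with $N$ columns, $O(w\log(N/\delta))$ rows and entries in $\{0,\pm1\}$, which can be described by $O(N\log^2(Nw/\delta))$ bits and has the following property. For every $y\in\R^N$, with probability $1-\delta$ one can compute from $Uy$ numbers $\underline y_i\ge0$ such that $|y_i|-\|y\|_2/\sqrt w\le\underline y_i\le|y_i|$ for all $i$.
\end{lemma}
\begin{proof}
\textsc{Count-Sketch}~\cite{CCF} gives $\hat y$ with $\|\hat y-y\|_\infty\le\|y\|_2/(4\sqrt w)$. The sketch of~\cite{AMS} gives a number $E$ with $\|y\|_2\le E\le2\|y\|_2$. Put $\underline y_i=\max\{0,|\hat y_i|-E/(4\sqrt w)\}$.
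\end{proof}

\begin{theorem}\label{thm:eachub}
For $p\ge2$, the for-each version can be solved with $\tO(d^{p/2}/\eps^2)$ bits.
\end{theorem}
\begin{proof}
\emph{Sampling.} Let $\mu$ be as in Lemma~\ref{lem:lewis}, and let $\pi_i=(\mu_i+1/n)/2$. Put $N=\lceil200d^{p/2}/\eps^2\rceil$. Form a matrix $B$ with $N$ independent rows, each equal to $(N\pi_i)^{-1/p}a_i$ with probability $\pi_i$. We keep the original coordinates here, so no change of basis has to be stored.

Fix a query $x$, and write $F=F_A(x)$ and $y=Bx$. By~\eqref{eq:lewis}, $\|y\|_\infty^p\le\eps^2F/100$. Since $\E\|y\|_p^p=F$, Chebyshev's inequality gives $\|y\|_p^p=(1\pm\eps)F$ with probability $0.99$. We condition on this event. Round the scaling factors to relative accuracy $\eps$ on a common grid. Then the entries of $B$ have $O(\log(nd/\eps))$ bits, $\|y\|_p^p=(1\pm C\eps)F$, and $\|y\|_\infty^p\le C\eps^2F$. By H\"older's inequality,
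\begin{equation}\label{eq:flat}
\|y\|_2^2\,\|y\|_{2p-2}^{2p-2}\le N^{1-2/p}\|y\|_p^{p+2}\|y\|_\infty^{p-2}\le C(N\eps^2)^{1-2/p}F^2\le Cd^{p/2-1}F^2.
\end{equation}

\emph{The sketch.} Let $J=\lceil\log_2N\rceil+7$ and $I_0=[N]$. For $l<J$, choose independent uniform signs $\xi_{l,i}$, and let $I_{l+1}=\{i\in I_l:\xi_{l,i}=-1\}$. Let $U_l$ be independent matrices from Lemma~\ref{lem:cs}, with $\delta=1/(100J)$ and $w=CJ^4d^{p/2-1}/\eps^2$. We store the signs, the matrices $U_l$, and the products $U_lB_{I_l}$, where $B_{I_l}$ is $B$ with the rows outside $I_l$ set to zero. This takes $\tO(N+wd)=\tO(d^{p/2}/\eps^2)$ bits.

\emph{The estimator.} From $U_lB_{I_l}x=U_ly_{I_l}$ compute the numbers $\underline y_{l,i}$ of Lemma~\ref{lem:cs}, and output
\[
\hat F=\sum_{l<J}2^l\sum_{i\in I_l}\xi_{l,i}\,\underline y_{l,i}^{\,p}.
\]
With probability $0.99$ the set $I_J$ is empty. In that case, telescoping $2^l\|y_{I_l}\|_p^p-2^{l+1}\|y_{I_{l+1}}\|_p^p$ gives
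\[
\|y\|_p^p-\hat F=\sum_{l<J}E_l,\qquad E_l=2^l\sum_{i\in I_l}\xi_{l,i}\big(|y_i|^p-\underline y_{l,i}^{\,p}\big).
\]
Let $\mathcal E_l$ be the event that $U_l$ succeeds on $y_{I_l}$ and that $\|y_{I_l}\|_s^s\le100J2^{-l}\|y\|_s^s$ for $s\in\{2,2p-2\}$. By Markov's inequality, it fails with probability at most $3/(100J)$. On $\mathcal E_l$ we have
\[
0\le|y_i|^p-\underline y_{l,i}^{\,p}\le p|y_i|^{p-1}\|y_{I_l}\|_2/\sqrt w.
\]
The event $\mathcal E_l$ and the numbers $\underline y_{l,i}$ are determined by $I_l$ and $U_l$, which are independent of the signs $\xi_{l,i}$. Hence~\eqref{eq:flat} gives $\E[E_l^2\mathbf 1_{\mathcal E_l}]\le CJ^2d^{p/2-1}F^2/w$. By the triangle inequality and the choice of $w$, the sum $\sum_lE_l\mathbf 1_{\mathcal E_l}$ has $L_2$ norm at most $\eps F/10$. Altogether $\hat F=(1\pm C\eps)F$ with probability at least $0.94$. Rescale $\eps$.
\end{proof}

\section{Upper Bounds for Even $p$}

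For even $p$, the function $F_A$ is linear in the tensor $x^{\otimes p}$. Sampling makes the Frobenius norm of the residual tensor small. We then compress the residual either by a linear sketch or by greedy rank-one approximation, as in Frieze and Kannan~\cite{FK}.

\begin{theorem}\label{thm:evenub}
Let $p\ge4$ be even. The for-all version can be solved with $\tO(d^{p/2+1}/\eps)$ bits, and the for-each version with $\tO(d^{(p+1)/2}/\eps)$ bits.
\end{theorem}
\begin{proof}
Both bounds exceed $d^2$, so we can afford to store a change of basis. First store $d$ rows of $A$ of maximal volume, and use their linear forms as coordinates. By Cramer's rule all entries of the matrix now lie in $[-1,1]$, and the matrix contains the identity. By~\eqref{eq:lewis}, the further map to Lewis coordinates and its inverse have norm $\poly(nd)$. It therefore suffices to store this map, and all real numbers below, to $O(\log(nd/\eps))$ bits.

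In Lewis coordinates $F_A(x)=\ip{T}{x^{\otimes p}}$, where $T=\sum_i\mu_iu_i^{\otimes p}$. By~\eqref{eq:lewis}, additive error $\alpha=\eps d^{-p/2}$ on unit vectors is enough. Let $T_0$ be the average of $t$ tensors $u_i^{\otimes p}$ sampled from $\mu$. In some outcome, $E=T-T_0$ satisfies $\|E\|_F^2\le1/t$. Store the $t$ sampled vectors.

For the for-all version take $t=\lceil1/\alpha\rceil$. While some unit vector $v$ has $|\ip{E}{v^{\otimes p}}|>\alpha$, subtract $\sign(\ip{E}{v^{\otimes p}})\,\alpha v^{\otimes p}$ from $E$, and store $v$ with this sign. Each step decreases $\|E\|_F^2$ by at least $\alpha^2$, so there are at most $1/(t\alpha^2)\le1/\alpha$ steps. The final residual is at most $\alpha$ on every unit query. The total size is $\tO(d/\alpha)$.

For the for-each version take $t=\lceil1/(\alpha\sqrt d)\rceil$. Let $\xi$ be a tensor of $4$-wise independent signs, which has a seed of $O(\log d)$ bits. For unit $x$, the product $\ip{E}{\xi}\ip{x^{\otimes p}}{\xi}$ has mean $\ip{E}{x^{\otimes p}}$ and variance at most $2\|E\|_F^2\le2/t$~\cite{AMS}. Store $\lceil20/(t\alpha^2)\rceil$ independent pairs consisting of a seed and the number $\ip{E}{\xi}$, and average the products. By Chebyshev's inequality the error is at most $\alpha$ with probability $0.9$. The total size is $\tO(d^2+td+1/(t\alpha^2))=\tO(\sqrt d/\alpha)$.
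\end{proof}

\section{Upper Bounds in Small Dimensions}

In this section $p>0$ is arbitrary. For vectors $a_1,\dots,a_N$ in the unit ball of $\R^d$, write $f(x)=(|\ip{a_i}{x}|^p)_{i\le N}\in\R^N$.

\subsection{Approximating the Queries by a Subspace}

We cover the queries by cells on which almost every coordinate of $f$ is close to a polynomial. The number of cells is bounded by a sampling argument that goes back to Dudley~\cite{Dud}. We can afford to lose a factor $(d\log N)^{O(d)}$ in this count, because only its $(d-1)$-st root matters.

\begin{lemma}\label{lem:width}
For $N\ge100$ there is a subspace $W\subseteq\R^N$ with $\dim W\le N/100$ such that, for all $\|x\|_2\le1$,
\[
\dist(f(x),W)\le(d\log N)^C\,N^{\frac12-\frac{2p+1}{2(d-1)}}.
\]
\end{lemma}
\begin{proof}
Let $\delta=C_1d^2\log^3(dN)\,N^{-1/(d-1)}$ for a large constant $C_1$. It suffices to achieve distance $Cd^{p+1/2}\sqrt N\,\delta^{p+1/2}$. If $\delta\ge1/2$, take $W=\{0\}$. So assume $\delta<1/2$, and note that $\log(1/\delta)\le\log N$.

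Every $x$ in the unit ball is a multiple, by a factor in $[-1,1]$, of a point in one of the $d$ faces $\{x:x_j=1,\ \|x\|_\infty\le1\}$. By homogeneity we may treat each face $P$ separately and add up the resulting subspaces.

Put $\delta_0=\delta^{1+1/(2p)}$. Partition $[-\sqrt d,\sqrt d]$ into the \emph{central} interval $[-\delta_0,\delta_0]$ and intervals with endpoints $\pm\delta_0(1+\frac1{4d})^h$, $h\ge0$. There are $O(d\log(dN))$ intervals. Call $x,x'\in P$ \emph{close} if $\|x-x'\|_\infty\le\delta$ and, for all but at most $\delta N$ indices $i$, the numbers $\ip{a_i}{x}$ and $\ip{a_i}{x'}$ lie in the same interval.

\emph{The number of cells.} Suppose that $P$ contains $K\ge3$ points, no two of them close. Sample $\lceil2\ln K/\delta\rceil$ indices at random. A pair of points whose intervals differ at more than $\delta N$ indices agrees at all sampled indices with probability at most $K^{-2}$. So some sample distinguishes all such pairs.

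Consider the affine functions $\ip{a_i}{x}-e$, with $i$ sampled and $e$ an endpoint, together with the functions $x_j-h\delta$, with $h\in\Z$ and $|h\delta|\le1$. There are $H\le Cd\log(dN)\ln K/\delta$ of them, and the $K$ points have distinct sign patterns with respect to them. On an affine space of dimension $d-1$, such a family has at most $\sum_{i<d}2^i\binom Hi\le(2H+1)^{d-1}$ patterns in $\{-,0,+\}^H$. Taking logarithms gives $\ln K\le Cd(\log(dN)+\ln\ln K)$, so $\ln K\le Cd\log(dN)$. Substituting this into the bound on $H$,
\[
K\le\big(Cd^2\log^2(dN)/\delta\big)^{d-1}.
\]
Take a maximal such set of points. For each of its points $x^{(0)}$, let the \emph{cell} $P_0$ consist of all points close to $x^{(0)}$. The cells cover $P$.

\emph{Approximation on one cell.} Choose $x^{(1)},\dots,x^{(e)}\in P_0$, with $e\le d-1$, so that the vectors $x^{(t)}-x^{(0)}$ form a basis of the span of $P_0-x^{(0)}$ whose volume is at least half the supremum. By Cramer's rule, every vector of $P_0-x^{(0)}$ is a combination of this basis with coefficients in $[-2,2]$. Put
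\[
b_i=\ip{a_i}{x^{(0)}},\qquad o_i=\sup_{x\in P_0}|\ip{a_i}{x-x^{(0)}}|\le\sqrt d\,\delta.
\]
Call $i$ \emph{bad} if some $\ip{a_i}{x^{(t)}}$ lies in a different interval from $b_i$. At most $d\delta N$ indices are bad. If $i$ is not bad, then $o_i\le4d\delta_0$ when $b_i$ is central, and $o_i\le2(d-1)|b_i|/(4d)<|b_i|/2$ when it is not.

If $o_i<|b_i|/2$, replace $|\ip{a_i}{x}|^p$ by its Taylor polynomial about $x^{(0)}$ of degree $g=\lceil(p+\frac12)\log_2(1/\delta)\rceil$. By the binomial series, the error on $P_0$ is at most $C|b_i|^p2^{-g}\le Cd^{p/2}\delta^{p+1/2}$.

Otherwise replace it by $0$, with error at most $(3o_i)^p$. This is at most $(3\sqrt d\,\delta)^p$ for bad $i$, and at most $(12d)^p\delta^{p+1/2}$ for the other $i$.

The squared errors sum to at most $Cd^{2p+1}N\delta^{2p+1}$, as required. The approximation is a polynomial map of degree at most $g$ in $d-1$ variables, so its values span a space of dimension at most $(g+1)^{d-1}$. Summing over all cells and faces,
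\[
\dim W\le d\,\big(Cd^2\log^3(dN)/\delta\big)^{d-1}=d\,(C/C_1)^{d-1}N\le N/100.\qedhere
\]
\end{proof}

\subsection{Halving}

For a probability vector $\mu$ on unit vectors $u_i$, write $F_\mu(x)=\sum_i\mu_i|\ip{u_i}{x}|^p$.

\begin{lemma}\label{lem:halve}
Let $\mu$ have support of size $N\ge200$, and let $N'=\lceil N/2\rceil$. Suppose that for any $N'$ vectors in the unit ball there is a subspace $W$ with $\dim W\le N'/100$ and $\dist(f(x),W)\le\Delta$ for all unit $x$. Then there is a probability vector $\mu'$, supported on at most $7N/8$ of the same points, with
\[
\sup_{\|x\|_2=1}|F_\mu(x)-F_{\mu'}(x)|\le C\big(\Delta\sqrt{d\log N}+N^{-p}\big)/N.
\]
\end{lemma}
\begin{proof}
The $N'$ smallest weights are at most $2/N$. For these indices put $a_i=(N\mu_i/2)^{1/p}u_i$. Take a net of the unit sphere with mesh $N^{-(p+1)/\min\{1,p\}}$ and size $N^{O(d)}$.

Apply Lemma~\ref{lem:LM} in $\R^{N'}$. Use threshold $0$ for a basis of $W$ and for the vector $(\mu_i)$. For each $x$ in the net, use threshold $C\sqrt{d\log N}$ for the component of $f(x)$ orthogonal to $W$. The hypothesis holds because $N'/100+2\le N'/16$. The resulting vector $s$ satisfies $\sum_i\mu_is_i=0$, and $|\ip{s}{f(x)}|\le C\Delta\sqrt{d\log N}$ on the net. Passing from the net to the sphere adds at most $CN^{-p}$.

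After replacing $s$ by $-s$ if necessary, at least $N/8$ of its coordinates equal $-1$. Set $\mu_i'=\mu_i(1+s_i)$ on the chosen indices and $\mu_i'=\mu_i$ elsewhere. Then $F_{\mu'}(x)-F_\mu(x)=\frac2N\ip{s}{f(x)}$.
\end{proof}

\begin{theorem}\label{thm:smallub}
Every matrix with $d$ columns has a coreset of size $(d\log(1/\eps))^C\eps^{-2(d-1)/(d+2p)}$.
\end{theorem}
\begin{proof}
Work in Lewis coordinates, where additive error $\eps d^{-q}$ on the unit sphere suffices. Let $\beta=(d+2p)/(2(d-1))$, so that $1/2\le\beta\le p+1$. By Lemmas~\ref{lem:width} and~\ref{lem:halve}, a support of size $N$ can be reduced by a factor $7/8$ at the cost of an error $(d\log N)^CN^{-\beta}$. Repeat until the size is at most $N_0$. The sizes decrease geometrically and $\beta\ge1/2$, so the total error is at most $(d\log N_0)^CN_0^{-\beta}$, with a larger $C$. This is at most $\eps d^{-q}$ for $N_0=(d\log(1/\eps))^{C'}\eps^{-1/\beta}$ and $C'$ large enough.
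\end{proof}

The same procedure shows that the logarithmic losses in the lower bounds cannot all be removed.

\begin{proposition}\label{prop:logs}
Fix $K\ge1$, and let $\log(1/\eps)\le d\le K\log(1/\eps)$ with $\eps\le\eps_0(p,K)$. Every matrix with $d$ columns has a coreset of size $O_{p,K}(d^{2q+2-2p}/\eps^2)$. In particular, $N_p(d,\eps)=o(d^q/\eps^2)$ for $p>3/2$. If $p>3$ and $n=\poly(1/\eps)$, there is a for-all sketch with $o(d/\eps^2)$ bits.
\end{proposition}
\begin{proof}
Constants in this proof may depend on $K$. Let $g=\lfloor cd\rfloor$, with $c$ so small that $\binom{d+g}{g}\le1/\eps$. By Jackson's theorem~\cite{Riv}, $|s|^p$ is within $Cg^{-p}$ of a polynomial of degree $g$ on $[-1,1]$. Let $W$ consist of the vectors $(P(a_i))_i$, where $P$ is a polynomial on $\R^d$ of degree at most $g$. For $N\ge200/\eps$, Lemma~\ref{lem:halve} applies with $\Delta=Cd^{-p}\sqrt N$, so one step has error at most $Cd^{-p}\sqrt{d\log N/N}$.

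Stop at $N_0=C'd^{2q+2-2p}/\eps^2$. Since $\log N_0=O(d)$, the total error is at most $Cd^{1-p}/\sqrt{N_0}$, which is at most $\eps d^{-q}$ for large $C'$. For $p>3/2$ we have $2q+2-2p<q$. For $p>3$ and $n=\poly(1/\eps)$, storing the coreset takes $O(N_0d\log(1/\eps))=O(d^{4-p}/\eps^2)$ bits.
\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be large enough for Theorems~\ref{thm:sharp} and~\ref{thm:largep}.

If $d<C\log(1/\eps)$, all powers of $d$ are logarithmic factors. The three lower bounds follow from Theorem~\ref{thm:smalllb} and Lemma~\ref{lem:message}. The three upper bounds follow from Theorem~\ref{thm:smallub}.

If $d\ge C\log(1/\eps)$, then $\eps^{-2(d-1)/(d+2p)}=\eps^{-2}\cdot\eps^{(4p+2)/(d+2p)}=\Theta(\eps^{-2})$. The lower bounds are Theorem~\ref{thm:sharp} for $p<2$ and Theorem~\ref{thm:largep} for $p>2$. The for-each upper bound for $p>2$ is Theorem~\ref{thm:eachub}, and the other upper bounds follow from Theorem~\ref{thm:known}.
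\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
The lower bounds are Theorem~\ref{thm:eveneach} and Corollary~\ref{cor:evenall}. Storing the coefficients of $F_A$ takes $\tO(d^p)$ bits, and Theorems~\ref{thm:eachub} and~\ref{thm:evenub} give the other upper bounds. For $p=2$ the terms supplied by Theorem~\ref{thm:evenub} are not needed, since $d^{3/2}/\eps\ge\min\{d/\eps^2,d^2\}$ and $d^2/\eps\ge d^2$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AMS} N.~Alon, Y.~Matias and M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.} 58, 1999.
\bibitem{ACK} A.~Andoni, J.~Chen, R.~Krauthgamer, B.~Qin, D.~P.~Woodruff and Q.~Zhang. On sketching quadratic forms. \emph{ITCS}, 2016.
\bibitem{BLM} J.~Bourgain, J.~Lindenstrauss and V.~Milman. Approximation of zonoids by zonotopes. \emph{Acta Math.} 162, 1989.
\bibitem{BO} V.~Braverman and R.~Ostrovsky. Generalizing the layering method of Indyk and Woodruff: recursive sketches for frequency-based vectors on streams. \emph{APPROX}, 2013.
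\bibitem{CCF} M.~Charikar, K.~Chen and M.~Farach-Colton. Finding frequent items in data streams. \emph{Theoret. Comput. Sci.} 312, 2004.
\bibitem{DK} F.~Dai and E.~Kosov. Weighted empirical approximation of $L_p$ norms for $p\in(1,2)$. arXiv:2612.02223, 2026.
\bibitem{Dud} R.~M.~Dudley. Central limit theorems for empirical measures. \emph{Ann. Probab.} 6, 1978.
\bibitem{FK} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19, 1999.
\bibitem{Gan} S.~Ganguly. Taylor polynomial estimator for estimating frequency moments. \emph{ICALP}, 2015.
\bibitem{GW} S.~Ganguly and D.~P.~Woodruff. High probability frequency moment sketches. \emph{ICALP}, 2018.
\bibitem{Ind} P.~Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{J. ACM} 53, 2006.
\bibitem{IW} P.~Indyk and D.~P.~Woodruff. Optimal approximations of the frequency moments of data streams. \emph{STOC}, 2005.
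\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{Lew} D.~R.~Lewis. Finite dimensional subspaces of $L_p$. \emph{Studia Math.} 63, 1978.
\bibitem{Li1} Y.~Li. A near-optimal lower bound for $\ell_p$-subspace embeddings, $1\le p<2$. arXiv:2608.14201, 2026.
\bibitem{Li2} Y.~Li. Optimal embeddings of constant-dimensional subspaces of $L^p$ into $\ell_p^N$. arXiv:2607.11747, 2026.
\bibitem{LLW} Y.~Li, H.~Lin and D.~P.~Woodruff. The $\ell_p$-subspace sketch problem in small dimensions with applications to support vector machines. \emph{SODA}, 2023.
\bibitem{LWW} Y.~Li, R.~Wang and D.~P.~Woodruff. Tight bounds for the subspace sketch problem with applications. \emph{SIAM J. Comput.} 50, 2021. arXiv:1904.05543.
\bibitem{LM} S.~Lovett and R.~Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.} 44, 2015.
\bibitem{Mat} J.~Matou\v{s}ek. Improved upper bounds for approximation by zonotopes. \emph{Acta Math.} 177, 1996.
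\bibitem{OS} S.~Oymak and M.~Soltanolkotabi. Toward moderate overparameterization: global convergence guarantees for training shallow neural networks. \emph{IEEE J. Sel. Areas Inf. Theory} 1, 2020.
\bibitem{RR} V.~Reis and T.~Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.
\bibitem{Riv} T.~J.~Rivlin. \emph{An Introduction to the Approximation of Functions}. Dover, 1981.
\bibitem{SZ} G.~Schechtman and A.~Zvavitch. Embedding subspaces of $L_p$ into $\ell_p^N$, $0<p<1$. \emph{Math. Nachr.} 227, 2001.
\bibitem{Sie} J.~W.~Siegel. Optimal approximation of zonoids and uniform approximation by shallow neural networks. arXiv:2307.15285, 2023.
\bibitem{Tal90} M.~Talagrand. Embedding subspaces of $L_1$ into $\ell_1^N$. \emph{Proc. Amer. Math. Soc.} 108, 1990.
\bibitem{Tal95} M.~Talagrand. Embedding subspaces of $L_p$ in $\ell_p^N$. In \emph{Geometric Aspects of Functional Analysis}, Birkh\"auser, 1995.
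\bibitem{WWXZ} L.~Wang, D.~P.~Woodruff, S.~Xie and S.~Zhou. Space-optimal streaming algorithms via efficient encodings. arXiv:2611.40650, 2026.
\bibitem{W14} D.~P.~Woodruff. Sketching as a tool for numerical linear algebra. \emph{Found. Trends Theor. Comput. Sci.} 10, 2014.
\bibitem{WY} D.~P.~Woodruff and T.~Yasuda. Online Lewis weight sampling. \emph{SODA}, 2023.
\end{thebibliography}

\end{document}
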